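\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\mc}[1]{\mathcal{#1}}
\newtheorem{openproblem}{Open Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\title{A Three-Quarters Approximation for Dynamic Matching Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider estimating the maximum matching size of an $n$-vertex graph under edge insertions and deletions. With $\widetilde{O}(\sqrt{n})$ update time, the best approximation ratio has been $2/3-\epsilon$ for general graphs [Bernstein and Stein; SODA 2016] and about $2/3+10^{-6}$ for bipartite graphs [Behnezhad; SODA 2023]. We obtain ratio $3/4-\epsilon$ for general graphs in $\sqrt{n}\cdot\poly(\log n,1/\epsilon)$ worst-case update time, against adaptive adversaries. For this ratio, only barely sublinear update times were known.

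The algorithm rests on a new property of the edge-degree constrained subgraph (EDCS). An EDCS may contain no more than $2/3$ of a maximum matching. We show that it can nevertheless be used to choose a matching whose every maximal extension is an almost $3/4$-approximation, in expectation over the choice. The matching comes from a concave program that rewards each vertex, according to its EDCS degree, for remaining unmatched.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an $n$-vertex graph that undergoes edge insertions and deletions, and let $\mu(G)$ be its maximum matching size. How well can $\mu(G)$ be approximated with a given amount of time per update? The known answers fall into three regimes.

\paragraph{Polylogarithmic Time:} A maximal matching, and hence a $1/2$-approximation, can be maintained in $\poly\log n$ time \cite{BGS11}. Behnezhad \cite{Beh23} and Bhattacharya, Kiss, Saranurak, and Wajc \cite{BKSW23} discovered that one can do better when only the size is required, by periodically calling a sublinear time estimator. They reached ratio $2-\sqrt2-\epsilon\approx .585$ in bipartite graphs. Azarmehr, Behnezhad, and Roghani \cite{ABR24} extended this ratio to all graphs.

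\paragraph{Almost Linear Time:} A $(1-\epsilon)$-approximate matching can be maintained in $O(n/\epsilon^2)$ time \cite{GP13}, and even in $n/2^{\Omega(\sqrt{\log n})}$ time for fixed $\epsilon$ \cite{Liu24}. For the size, Bhattacharya, Kiss, and Saranurak \cite{BKS23} achieved $n^{1-\Omega_\epsilon(1)}$ time, where the saving in the exponent is a small constant depending on $\epsilon$. The running times in \cite{BG24,AKK25} are expressed through the density of ordered Ruzsa--Szemer\'edi graphs, and the published bounds on this density do not make them truly sublinear.

\paragraph{Square-Root Time:} In between lies the $(2/3-\epsilon)$-approximation in $O_\epsilon(\sqrt n)$ time of Bernstein and Stein \cite{BS15,BS16}; see also \cite{GSSU22,Kiss22}. It maintains a sparsifier called the \emph{edge-degree constrained subgraph} (EDCS), for which the ratio $2/3$ is tight. No other sparsifier of size $\widetilde O(n)$ does better in one-way communication \cite{GKK12}. Behnezhad \cite{Beh23} showed that this barrier does not apply to dynamic matching size: in bipartite graphs, ratio $2/3+\delta_0$ is attainable in $O(\sqrt n)$ time, with $\delta_0$ of order $10^{-6}$. To our knowledge, this result has neither been improved nor extended to general graphs.

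\begin{openproblem}\label{open}
In $\widetilde O(\sqrt n)$ update time, can one get substantially past $2/3$? Can one get past it at all in general graphs?
\end{openproblem}

We answer both questions for the matching size.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$, there is a randomized fully dynamic algorithm for general graphs that maintains a number $\widetilde\mu$ such that, after each update, w.h.p.
\[
(3/4-\epsilon)\,\mu(G)\le\widetilde\mu\le\mu(G).
\]
Its worst-case update time is $\sqrt n\cdot\poly(\log n,1/\epsilon)$, and it works against adaptive adversaries.
\end{theorem}

Theorem~\ref{thm:main} follows from a static statement about the EDCS, which we define in Section~\ref{sec:prelim}. Write $G-M$ for the graph obtained from $G$ by deleting all edges that touch a vertex matched by $M$. Every maximal matching of $G$ that contains $M$ has at least $|M|+\frac12\mu(G-M)$ edges.

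\begin{theorem}\label{thm:edcs}
Let $1/\epsilon\ge 6$ be an integer, let $\beta\ge\epsilon^{-3}$, and let $H$ be a $(\beta,(1-\epsilon)\beta)$-EDCS of an $n$-vertex graph $G$. There is a randomized algorithm that, given $H$, makes $n\cdot\poly(1/\epsilon)$ adjacency matrix queries to $G$, runs in $\widetilde O(\beta n)\cdot\poly(1/\epsilon)$ time, and returns a matching $M$ of $G$ with
\[
\E\Big[\,|M|+\tfrac12\,\mu(G-M)\Big]\ \ge\ \tfrac34\,\mu(G)-28\epsilon n .
\]
\end{theorem}

\paragraph{Comparison to Earlier Characterizations:} Assadi and Behnezhad \cite{AB21} and Behnezhad \cite{Beh23} go beyond $2/3$ by describing the instances on which an EDCS is nearly tight. The closest result to ours is in \cite{Beh23}. It shows that if $G$ is bipartite and $\mu(H)\le(2/3+\delta)\mu(G)$, then matching the low-degree vertices of $H$ to its medium-degree vertices leaves a large matching among the free vertices. The error in this statement is a large multiple of $\sqrt\delta$, so it is useful only for tiny $\delta$. We take from \cite{Beh23} the idea of matching low-degree vertices first and then completing greedily. Theorem~\ref{thm:edcs}, however, does not separate tight instances from the rest. It follows from a single charging argument that applies to every graph.

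\subsection{Perspective: What Remains Open}

The central question of the area is whether ratio $1-\epsilon$ is possible in $\poly\log n$ time, and we do not resolve it. We also do not maintain the edges of a $3/4$-approximate matching. The matching $M$ of Theorem~\ref{thm:edcs} is explicit, but its extension is only counted.

Our reduction does show where the two remaining costs arise. The $\sqrt n$ comes entirely from maintaining and reading the EDCS, since all other work amortizes to $\poly(\log n,1/\epsilon)$ per update. The only step that is not explicit is a single maximal matching in an induced subgraph. We make no claim that $3/4$ is optimal for this update time.

\section{Technical Overview}

Suppose for now that $\mu(G)=\Omega(n)$, so that an estimate remains valid for $\epsilon n$ updates. As in \cite{Beh23}, we maintain an EDCS $H$ with $\beta\approx\sqrt n$. Once every $\epsilon n$ updates, we choose a matching $M$ and run the $\widetilde O(n)$-time estimator of \cite{Beh21} on $G-M$. The task is to choose $M$ well while seeing almost nothing of $G$ outside $H$.

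\paragraph{Rewarding Free Vertices:} Call $d_v\approx\deg_H(v)/\beta$ the \emph{level} of $v$. Roughly, the edges of $H$ satisfy $d_u+d_v\le1$, and all other edges satisfy $d_u+d_v\ge1$. A maximum matching of $H$ can be a poor choice, because it may be a $2/3$-approximation that is already maximal in $G$. The unseen edges lie at vertices of high level, so these are the vertices we should try to leave free. We therefore pay a vertex of level $d$ the reward $\frac14\min\{\frac{d}{1-d},1\}$ for being free, and maximize the matching size plus the rewards.

\paragraph{Charging Along the EDCS:} The dual of this program gives prices $y_v$ that form a fractional vertex cover of $H$. They divide $|M|$ among the matched vertices. We then move charge along the edges of $H$, from expensive vertices to cheap ones. Our aim is that every edge of an optimal matching $M^\star$ collects $3/4$, where an edge with two free endpoints gets an extra $1/2$ from the greedy extension.

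At level $1/2$ this is simple. Every vertex has price at least $1/4$, with equality if it is free. A vertex of price $y$ receives $\max\{\frac12-y,-\frac14\}$ from its neighbors, and these amounts sum to at most zero on a regular graph because $y$ is a cover. Afterwards a free vertex holds $1/4$ and a matched vertex holds at least $1/2$. So an unseen edge between two such vertices collects at least $3/4$ in every case. No vertex loses more than $1/4$, which is what the edges of $M^\star\cap H$ can afford.

\paragraph{Unequal Levels:} Now take an unseen edge between a matched vertex of level $d<1/2$ and a free vertex of level $1-d$, and put $r=d/(1-d)$. The same scheme gives this edge only $r/2+1/(4r)$, which is below $3/4$ when $1/2<r<1$. We repair this by giving each such low vertex a larger reward on a small fraction of its capacity. The objective becomes concave, and its optimum is fractional. Section~\ref{sec:key} gives explicit transfers that work for all pairs of levels.

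\paragraph{Rounding in General Graphs:} For the greedy extension to collect its share, the two endpoints of an unseen edge must be left free almost independently. We round by flipping alternating paths. This correlates only the two ends of a path, and there are only $O_\epsilon(n)$ such pairs. We query them all, add the edges we find to the known subgraph, and solve again. An edge of $M^\star$ can be discovered only once, so in a typical one of $1/\epsilon$ rounds the correlations are harmless.

\section{Preliminaries}\label{sec:prelim}

We write $\widetilde O(f)$ for $f\cdot\poly\log n$ and $(t)_+$ for $\max\{t,0\}$. An event holds \emph{w.h.p.} if it has probability at least $1-n^{-c}$, for a constant $c$ of our choice. Dynamic graphs start with no edges.

For a graph $K$ on $V$, let $P(K)$ be the convex hull of its matchings. By Edmonds' theorem \cite{Edm65}, $P(K)$ consists of the vectors $x\ge0$ with $\sum_{e\ni v}x_e\le1$ for every vertex $v$ and $\sum_{e\subseteq S}x_e\le\lfloor|S|/2\rfloor$ for every odd set $S$. We write $|x|=\sum_e x_e$, and call $c_v=1-\sum_{e\ni v}x_e$ the \emph{free capacity} of $v$ under $x$.

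\begin{definition}[\cite{BS15}]
A subgraph $H\subseteq G$ is a \emph{$(\beta,\beta_-)$-EDCS} if $\deg_H(u)+\deg_H(v)$ is at most $\beta$ for each edge $uv$ of $H$, and at least $\beta_-$ for each edge $uv$ of $G$ outside $H$.
\end{definition}

We use three known algorithms.

\begin{proposition}[\cite{GSSU22}; see also {\cite[Section~2]{BBKS25}}]\label{prop:edcs}
For $\epsilon^{-3}\le\beta\le n$, a $(\beta,(1-\epsilon)\beta)$-EDCS of a fully dynamic graph can be maintained deterministically in $(n/\beta)\cdot\poly(1/\epsilon)$ worst-case update time.
\end{proposition}

\begin{proposition}[\cite{Beh21}]\label{prop:sublinear}
Given adjacency matrix access to an $n$-vertex graph $G'$, a randomized algorithm running in $\widetilde O(n/\epsilon^3)$ time returns a number $g\in[0,n]$ such that w.h.p. $\frac12\mu(G')-\epsilon n\le g\le\mu(G')$.
\end{proposition}

\begin{proposition}[\cite{DP14}]\label{prop:mwm}
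In a graph with $m$ edges of nonnegative weight, a matching whose weight is at least $1-\eta$ times the maximum can be found in $O(m\eta^{-1}\log\eta^{-1})$ time.
\end{proposition}

\section{The Dynamic Algorithm}

Following \cite{Beh23}, we first build a \emph{semi-dynamic} algorithm. It reports an estimate only when asked, and it is allowed an additive error.

\begin{lemma}\label{lem:semi}
For every $\gamma>0$, there is a data structure for fully dynamic $n$-vertex graphs that processes each update deterministically in $\widetilde O(\sqrt n)\cdot\poly(1/\gamma)$ worst-case time. When queried, it uses fresh randomness and $\widetilde O(n^{3/2})\cdot\poly(1/\gamma)$ time to return $\widetilde\mu\in[-n,2n]$ with
\[
\tfrac34\mu(G)-\gamma n\le\E[\widetilde\mu]\le\mu(G).
\]
\end{lemma}

The next lemma is the reduction of \cite[Lemma~4.1]{Beh23}, which uses the vertex sparsification of \cite{AKL16,Kiss22}. We claim no novelty for it, and include a proof in Appendix~\ref{app:reduction} for completeness.

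\begin{lemma}\label{lem:reduction}
Lemma~\ref{lem:semi} implies Theorem~\ref{thm:main}.
\end{lemma}

\subsection{The Semi-Dynamic Algorithm (Proof of Lemma~\ref{lem:semi} via Theorem~\ref{thm:edcs})}

Let $\epsilon=1/\lceil 32/\gamma\rceil$, where we may assume $\gamma\le1$. If $n<\epsilon^{-6}$, we store the graph and answer queries exactly. So assume $n\ge\epsilon^{-6}$ and let $\beta=\lceil\sqrt n\rceil\ge\epsilon^{-3}$.

\paragraph{Data Structures:} We keep the edges of $G$ in a balanced search tree, which answers adjacency matrix queries in $O(\log n)$ time. We also maintain a $(\beta,(1-\epsilon)\beta)$-EDCS $H$ by Proposition~\ref{prop:edcs}. Together these meet the bound on the update time.

\paragraph{The Query Algorithm:} A query makes one call to Theorem~\ref{thm:edcs} and one call to the sublinear estimator.

\begin{algo}\label{alg:query}\leavevmode
\begin{enumerate}[itemsep=0pt]
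\item Compute a matching $M$ by applying Theorem~\ref{thm:edcs} to $H$.
\item Compute $g$ by applying Proposition~\ref{prop:sublinear} to $G-M$.
\item Return $\widetilde\mu=|M|+g-\epsilon n$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Lemma~\ref{lem:semi}]
An adjacency query to $G-M$ needs one query to $G$ and a check of both endpoints. So Algorithm~\ref{alg:query} runs in the stated time. The guarantee on $g$ fails with probability at most $1/n\le\epsilon$, and hence
\[
\tfrac12\mu(G-M)-2\epsilon n\le\E[g\mid M]\le\mu(G-M)+\epsilon n .
\]
Since $|M|+\mu(G-M)\le\mu(G)$, we have $\E[\widetilde\mu]\le\mu(G)$. By Theorem~\ref{thm:edcs}, $\E[\widetilde\mu]\ge\frac34\mu(G)-31\epsilon n$.
\end{proof}

\section{From an EDCS to a Greedily Extendable Matching}

This section proves Theorem~\ref{thm:edcs}, apart from one lemma that we defer to Section~\ref{sec:key}. Fix $G,H,\beta,\epsilon$ as in the theorem.

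\subsection{A Structural Result on a Concave Program}

The \emph{level} of a vertex $v$ is
\[
d_v=\min\Big\{1,\ \frac{\deg_H(v)}{(1-\epsilon)\beta}\Big\}.
\]
All degrees in $H$ are below $\beta$, so $|H|\le\beta n/2$ and $|d_v-\deg_H(v)/\beta|\le2\epsilon$. The definition of an EDCS gives
\begin{equation}\label{eq:levels}
d_u+d_v\le1+2\epsilon\quad\text{for }uv\in H,\qquad\qquad d_u+d_v\ge1\quad\text{for }uv\in G\setminus H .
\end{equation}
For $d\in[0,1]$, let $r(d)=d/(1-d)$, with $r(1)=\infty$, and define
\[
\phi(d)=\tfrac14\min\{r(d),1\},\qquad\qquad
\kappa(d)=\begin{cases}r(d)/5&\text{if }\frac12<r(d)<1,\\0&\text{otherwise.}\end{cases}
\]
The \emph{reward} of a vertex of level $d$ for having free capacity $c\in[0,1]$ is
\[
U_d(c)=\phi(d)\,c+\big(\tfrac12-\phi(d)\big)\min\{c,\kappa(d)\}.
\]
This is a concave nondecreasing function, with slope $1/2$ up to $\kappa(d)$ and slope $\phi(d)$ afterwards. We abbreviate $\phi(d_v),\kappa(d_v),U_{d_v}$ to $\phi_v,\kappa_v,U_v$. For a graph $K$ with $H\subseteq K\subseteq G$, we maximize over $x\in P(K)$ the objective
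\[
F(x)=|x|+\sum_{v\in V}U_v(c_v).
\]
We call $x\in P(K)$ \emph{near-optimal} if $F(x)\ge\max_{P(K)}F-2\epsilon^2n$.

\begin{lemma}[Near-Optimal Solutions Leave Enough Room]\label{lem:key}
Let $H\subseteq K\subseteq G$, and let $x\in P(K)$ be near-optimal, with free capacities $c_v$. Then every matching $M^\star$ of $G$ satisfies
\[
|x|+\frac12\sum_{uv\in M^\star\setminus K}c_uc_v\ \ge\ \frac34|M^\star|-27\epsilon n .
\]
\end{lemma}

\subsection{Solving and Rounding the Program}

We solve the program by online gradient descent \cite{Zin03}, with a weighted matching as the response in each step.

\begin{lemma}\label{lem:solve}
Let $q=\epsilon^{-4}$. In $\widetilde O(|K|+n)\cdot\poly(1/\epsilon)$ time, we can find matchings $M_1,\dots,M_q$ of $K$ whose average $x$ is near-optimal.
\end{lemma}
\begin{proof}
Let $\eta=\epsilon^2$. For $w\in W:=\prod_v[\phi_v,\frac12]$, put
\[
L(x,w)=|x|+\sum_v\Big(w_vc_v+(\tfrac12-w_v)\kappa_v\Big).
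\]
Then $F(x)=\min_{w\in W}L(x,w)$. For fixed $w$, maximizing $L(\cdot,w)$ is a maximum weight matching problem with edge weights $1-w_u-w_v\in[0,1]$.

Start from any $w^1\in W$. In step $t$, use Proposition~\ref{prop:mwm} to find a matching $M_t$ with
\[
L(M_t,w^t)\ \ge\ \max_{x'\in P(K)}L(x',w^t)-\eta n\ \ge\ \max_{P(K)}F-\eta n .
\]
Let $h^t_v=\mathbf 1[v\text{ is free in }M_t]-\kappa_v\in[-1,1]$, which is the coefficient of $w_v$ in $L(M_t,w)$. Let $w^{t+1}_v$ be the point of $[\phi_v,\frac12]$ nearest to $w^t_v-\eta h^t_v$. For every $w\in W$,
\[
(w^{t+1}_v-w_v)^2\le(w^t_v-w_v)^2-2\eta h^t_v(w^t_v-w_v)+\eta^2 .
\]
Summing over $t$ gives $\sum_th^t_v(w^t_v-w_v)\le\frac1{8\eta}+\frac{\eta q}2\le\eta q$. Summing this over $v$, we get $\frac1q\sum_tL(M_t,w^t)\le L(x,w)+\eta n$ for every $w\in W$. Therefore $F(x)\ge\max_{P(K)}F-2\eta n$.
\end{proof}

Next we merge the $q$ matchings into one, in the manner of the swap rounding of Chekuri, Vondr\'ak, and Zenklusen \cite{CVZ11}. The procedure also records which pairs of vertices it has correlated.

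\begin{lemma}\label{lem:round}
Let $x$ be the average of matchings $M_1,\dots,M_q$, with free capacities $c_v$. In $O(qn)$ time, we can sample a matching $M\subseteq\bigcup_tM_t$ together with a set $\Lambda$ of at most $qn$ vertex pairs, such that $\E|M|=|x|$ and, for all $u\ne v$,
\[
\Pr[u\text{ and }v\text{ are both free in }M]\ \ge\ c_uc_v-\Pr[uv\in\Lambda].
\]
\end{lemma}
\begin{proof}
Let $M'_1=M_1$. For $t=2,\dots,q$, the symmetric difference $M'_{t-1}\oplus M_t$ consists of disjoint paths and even cycles. Obtain $M'_t$ from $M'_{t-1}$ by switching to the edges of $M_t$ on each of these components, independently with probability $1/t$. For each path component, switched or not, add the pair of its two ends to $\Lambda$. Return $M=M'_q$.

Define
\[
X^t_v=\frac1q\Big(t\cdot\mathbf 1[v\text{ is free in }M'_t]+\sum_{j>t}\mathbf 1[v\text{ is free in }M_j]\Big).
\]
Then $X^1_v=c_v$, and $X^q_v$ is the indicator that $v$ is free in $M$. Condition on the steps before $t$, and let $\Delta^t_v=X^t_v-X^{t-1}_v$. If $v$ is not an end of a path in step $t$, then $\Delta^t_v=0$. Otherwise $\Delta^t_v$ depends only on the coin of that path, and has mean zero and variance $(t-1)/q^2$. Thus $\E X^q_v=c_v$, which gives $\E|M|=|x|$.

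The increments $\Delta^t_u$ and $\Delta^t_v$ are conditionally independent unless $u$ and $v$ are the two ends of one path. In that case $uv\in\Lambda$, and their covariance is at least $-(t-1)/q^2$. Since $X^t_u$ and $X^t_v$ are martingales,
\[
\E[X^q_uX^q_v]=c_uc_v+\sum_{t=2}^q\E[\Delta^t_u\Delta^t_v]\ \ge\ c_uc_v-\Pr[uv\in\Lambda]\sum_{t=2}^q\frac{t-1}{q^2},
\]
and the last sum is less than $1$.
\end{proof}

\subsection{The Algorithm (Proof of Theorem~\ref{thm:edcs} via Lemma~\ref{lem:key})}

\begin{algo}\label{alg:static}\leavevmode
\begin{enumerate}[itemsep=0pt]
\item Compute the levels from $H$, and let $K_1=H$.
\item For $i=1,\dots,1/\epsilon$:
\begin{enumerate}[itemsep=0pt]
\item Find a near-optimal $x^i\in P(K_i)$ by Lemma~\ref{lem:solve}.
\item Round $x^i$ by Lemma~\ref{lem:round}, obtaining a matching $M^i$ and a set of pairs $\Lambda_i$.
\item Query every pair in $\Lambda_i$, and let $K_{i+1}=K_i\cup(\Lambda_i\cap E)$.
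\end{enumerate}
\item Return $M=M^i$ for a uniformly random $i\in\{1,\dots,1/\epsilon\}$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:edcs}]
The algorithm makes at most $n\epsilon^{-5}$ queries, and each $K_i$ has at most $\beta n/2+n\epsilon^{-5}$ edges. This gives the running time.

Fix a maximum matching $M^\star$ of $G$, and let $J_i=|M^\star\cap(K_{i+1}\setminus K_i)|$. Condition on the rounds before $i$, which determine $K_i$ and $x^i$. An edge of $M^\star\setminus K_i$ is counted by $J_i$ exactly when it lies in $\Lambda_i$. It belongs to $G-M^i$ when both its endpoints are free in $M^i$. Writing $c_v$ for the free capacities under $x^i$, Lemmas~\ref{lem:round} and~\ref{lem:key} give
\[
\E\Big[|M^i|+\tfrac12\mu(G-M^i)\Big]\ \ge\ |x^i|+\frac12\sum_{uv\in M^\star\setminus K_i}c_uc_v-\frac12\E J_i\ \ge\ \frac34\mu(G)-27\epsilon n-\frac12\E J_i .
\]
Remove the conditioning and average over $i$. We always have $\sum_iJ_i\le|M^\star|\le n/2$, so the last term costs at most $\epsilon n/4$.
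\end{proof}

\section{Proof of Lemma~\ref{lem:key}; the Charging Argument}\label{sec:key}

Earlier analyses of the EDCS also distribute the value of a solution according to degrees; see for instance \cite{BS16,AB19,BK22}. Here the amounts depend on both the degree and a dual price. We obtain the prices in Section~\ref{sec:prices} and define the transfers in Section~\ref{sec:transfers}. Section~\ref{sec:shares} bounds what each vertex holds after the transfers, and Section~\ref{sec:sum} adds up these bounds.

\subsection{Prices}\label{sec:prices}

Call a triple $(y,c,d)\in[0,1]^3$ \emph{admissible} if $y\ge\phi(d)$ and $c$ maximizes $U_d(c')-yc'$ over $c'\in[0,1]$. From the slopes of $U_d$, every admissible triple satisfies
\begin{equation}\label{eq:adm}
y>\phi(d)\ \Rightarrow\ c\le\kappa(d),\qquad\quad y<\tfrac12\ \Rightarrow\ c\ge\kappa(d),\qquad\quad y>\tfrac12\ \Rightarrow\ c=0 .
\end{equation}
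The next claim is an approximate form of complementary slackness. The number $z_e$ is the part of $e$ that is covered by odd sets, and $\xi_v$ is an error term.

\begin{claim}\label{cl:prices}
There are admissible triples $(\tilde y_v,\tilde c_v,d_v)$ for $v\in V$, and nonnegative numbers $\xi_v$ for $v\in V$, $z_e$ for $e\in K$, and $Z$, such that:
\begin{enumerate}[label=$(P\arabic*)$,itemsep=0pt,leftmargin=40pt]
\item $|\tilde c_v-c_v|\le\xi_v$ for every $v$, and $\sum_v\xi_v\le2\epsilon n$.
\item $(1-\tilde y_u-\tilde y_v)_+\le z_{uv}+\xi_u+\xi_v$ for every $uv\in K$.
\item $\sum_{e\in M^\star\cap K}z_e\le Z$ and $\sum_{e\in H}z_e\le n/\epsilon^2$.
\item $|x|\ge\sum_v\tilde y_v(1-\tilde c_v)+Z-7\epsilon n$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $k=\epsilon^{-2}$. Let $P'$ be the relaxation of $P(K)$ that keeps the odd set constraints only for $|S|\le k$. If $x'\in P'$, then $(1-1/k)x'\in P(K)$ by Edmonds' theorem. The rewards are nondecreasing, so this scaling lowers $F$ by at most $n/(2k)$. Hence $D:=\max_{P'}F$ satisfies $D\le F(x)+3\epsilon^2n$. Also $D\le n$, since $U_v\le1/2$.

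Let $U_v^*(y)=\max_{c'\in[0,1]}(U_v(c')-yc')\ge0$. By linear programming duality, there are $y_v\ge0$ for the vertices and $\zeta_S\ge0$ for the odd sets of size at most $k$ with the following properties. Setting $z_e=\sum_{S\supseteq e}\zeta_S$ and $Z=\sum_S\zeta_S\lfloor|S|/2\rfloor$,
\[
y_u+y_v+z_{uv}\ge1\quad\text{for all }uv\in K,\qquad\qquad D=\sum_v\big(y_v+U^*_v(y_v)\big)+Z .
\]
The function $y+U_v^*(y)$ is constant for $y\le\phi_v$ and increasing for $y\ge1$. So we may assume $\phi_v\le y_v\le1$. A matching has at most $\lfloor|S|/2\rfloor$ edges inside $S$, and $H$ has at most $k\lfloor|S|/2\rfloor$. Together with $Z\le D\le n$, this gives $(P3)$.

Define $\xi_v\ge0$ by $\xi_v^2=U_v^*(y_v)-U_v(c_v)+y_vc_v$. Then
\[
D-F(x)=\sum_v\xi_v^2+\Big(\sum_vy_v(1-c_v)+Z-|x|\Big).
\]
The expression in parentheses is nonnegative, as one sees by summing the dual constraints with weights $x_e$. So both terms on the right are at most $3\epsilon^2n$. By Cauchy--Schwarz, $\sum_v\xi_v\le2\epsilon n$.

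It remains to move each pair $(y_v,c_v)$ to an admissible one. This is a one-dimensional case of the Br{\o}ndsted--Rockafellar theorem \cite{BR65}. Let $\tilde c_v$ maximize $U_v(c')-y_vc'-\frac12(c'-c_v)^2$ over $[0,1]$, and let $\hat y_v=y_v+\tilde c_v-c_v$. By first-order optimality, $\tilde c_v$ also maximizes $U_v(c')-\hat y_vc'$. Comparing with $c'=c_v$ gives
\[
(\tilde c_v-c_v)^2\le\big(U_v(\tilde c_v)-y_v\tilde c_v\big)-\big(U_v(c_v)-y_vc_v\big)\le\xi_v^2 .
\]
Let $\tilde y_v$ be the point of $[\phi_v,1]$ nearest to $\hat y_v$. If $\hat y_v<\phi_v$ then $\tilde c_v=1$, and if $\hat y_v>1$ then $\tilde c_v=0$. So $(\tilde y_v,\tilde c_v,d_v)$ is admissible in all cases, and $|\tilde y_v-y_v|\le\xi_v$. This proves $(P1)$ and $(P2)$. Finally, $y_v(1-c_v)\ge\tilde y_v(1-\tilde c_v)-2\xi_v$, and so $(P4)$ holds with error $3\epsilon^2n+4\epsilon n\le7\epsilon n$.
\end{proof}

\subsection{Transfers}\label{sec:transfers}

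We define a function $\theta(y,d)$ on $[0,1]^2$. A vertex of price $y$ and level $d$ will receive $d\cdot\theta(y,d)$, which is about $\theta(y,d)/\beta$ along each of its edges in $H$. For $d\ge\frac12$, put $s=1/d\in[1,2]$ and
\[
\theta(y,d)=\begin{cases}
\min\big\{1,\ \frac1{4(1-d)}\big\}&\text{for }0\le y\le\frac14,\\[3pt]
\text{linear in }y&\text{for }\frac14\le y\le\frac12,\\[3pt]
\max\big\{s(1-y)-\frac{s^2}4,\ -\frac s4\big\}&\text{for }\frac12\le y\le1,
\end{cases}
\]
where the middle piece joins the other two continuously. For $d\le\frac12$, put
\begin{equation}\label{eq:anti}
\theta(y,d)=-\theta(1-y,1-d).
\end{equation}
The two definitions agree at $d=\frac12$, where both equal $1-2y$ truncated to $[-\frac12,\frac12]$. Thus \eqref{eq:anti} holds on all of $[0,1]^2$.

\begin{claim}\label{cl:theta}
The function $\theta$ is nonincreasing in $y$, nondecreasing in $d$, and $4$-Lipschitz in each variable. Moreover $|\theta|\le1$.
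\end{claim}
\begin{proof}
By \eqref{eq:anti}, it suffices to consider $d\ge\frac12$. The first piece takes values in $[\frac12,1]$, and its slope in $d$ lies in $[0,4]$. In the third piece, the two expressions have slopes $-s$ and $0$ in $y$. Their slopes in $d$ are $s^2(\frac s2-1+y)$ and $\frac{s^2}4$, and both lie in $[0,4]$ for $y\ge\frac12$. This piece is at least $-\frac12$, and at $y=\frac12$ it equals $\frac s2-\frac{s^2}4\in[0,\frac14]$. Hence the middle piece has slope in $[-4,0]$ in $y$. As a function of $d$, it is a convex combination of $\theta(\frac14,d)$ and $\theta(\frac12,d)$, so it inherits the remaining properties.
\end{proof}

The transfers create almost no value.

\begin{claim}\label{cl:balance}
With $\theta_v=\theta(\tilde y_v,d_v)$, we have $\sum_vd_v\theta_v\le18\epsilon n$.
\end{claim}
\begin{proof}
Let $uv\in H$. By \eqref{eq:anti} and Claim~\ref{cl:theta},
\[
\theta_u+\theta_v=\theta(\tilde y_u,d_u)-\theta(1-\tilde y_v,1-d_v)\le4(1-\tilde y_u-\tilde y_v)_++4(d_u+d_v-1)_+ .
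\]
By $(P2)$ and \eqref{eq:levels}, this is at most $4(z_{uv}+\xi_u+\xi_v+2\epsilon)$. Sum over $H$, divide by $\beta$, and apply $(P1)$, $(P3)$, and $\beta\ge\epsilon^{-3}$:
\[
\sum_v\frac{\deg_H(v)}\beta\,\theta_v\ \le\ \frac{4n}{\epsilon^2\beta}+4\sum_v\xi_v+4\epsilon n\ \le\ 16\epsilon n .
\]
Replacing $\deg_H(v)/\beta$ by $d_v$ adds at most $2\epsilon n$.
\end{proof}

\subsection{The Share of a Vertex}\label{sec:shares}

The \emph{share} of an admissible triple $(y,c,d)$ is
\[
\sigma=y(1-c)+d\,\theta(y,d).
\]
We need two kinds of lower bounds on it. Bounds in terms of the price will handle the edges of $M^\star$ inside $K$, and bounds in terms of the level will handle those outside $K$. Define
\[
b(y)=\begin{cases}y&\text{for }0\le y\le\frac14,\\[2pt]\frac18+\frac y2&\text{for }\frac14\le y\le\frac34,\\[2pt]y-\frac14&\text{for }\frac34\le y\le1,\end{cases}
\qquad\qquad f(d)=\tfrac14\min\{r(d),3\}.
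\]
Both functions are nonnegative and nondecreasing. The function $b$ is $1$-Lipschitz and satisfies $b(y)+b(1-y)=\frac34$. Also $f(d)+f(1-d)\ge\frac12$, because $r(d)\,r(1-d)=1$ for $0<d<1$.

In the next two proofs $d$ is fixed. We write $\psi(y)=y+d\,\theta(y,d)$, so that $\sigma=\psi(y)-yc$.

\begin{claim}[High Levels]\label{cl:high}
If $(y,c,d)$ is admissible and $d\ge\frac12$, then
\[
\sigma\ge b(y)\qquad\text{and}\qquad\sigma\ge c\,f(d)+(1-c)\big(\tfrac34-f(1-d)\big).
\]
\end{claim}
\begin{proof}
Here $\phi(d)=\frac14$ and $\kappa(d)=0$. Let $A=\frac34-f(1-d)=1-\frac1{4d}\ge\frac12$. We have $d\,\theta(\frac14,d)=\min\{d,r(d)/4\}\ge f(d)$, and therefore $\psi(\frac14)\ge\frac14+f(d)\ge A$.

If $y=\frac14$, then $\sigma\ge\frac14(1-c)+f(d)$. This is at least $f(d)\ge\frac14=b(y)$, and also at least $c\,f(d)+(1-c)A$.

If $y>\frac14$, then $c=0$ by \eqref{eq:adm}, so $\sigma=\psi(y)$. On $[\frac12,1]$, the definition of $\theta$ gives $\psi(y)=\max\{A,y-\frac14\}$. On $[\frac14,\frac12]$, the function $\psi$ is linear and is at least $A$ at both ends. So $\sigma\ge\max\{A,y-\frac14\}\ge b(y)$.
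\end{proof}

\begin{claim}[Low Levels]\label{cl:low}
If $(y,c,d)$ is admissible and $d<\frac12$, then
\[
\sigma\ge b(y)\ge f(d)\qquad\text{and}\qquad\sigma+\tfrac c2\ge\tfrac34-f(1-d).
\]
\end{claim}
\begin{proof}
Write $r=r(d)<1$ and $\kappa=\kappa(d)$. Admissibility gives $y\ge r/4$, and so $b(y)\ge r/4=f(d)$. Using \eqref{eq:anti}, together with $1/(1-d)=1+r$ and $d=r/(1+r)$, we find:
\begin{itemize}[itemsep=0pt]
\item On $[\frac r4,\frac12]$, we have $\psi(y)=(1-r)y+\frac{r(1+r)}4$. In particular,
\[
\psi(\tfrac r4)=\tfrac r2,\qquad\psi(\tfrac14)=\tfrac{1+r^2}4,\qquad\psi(\tfrac12)=\tfrac12-\tfrac{r(1-r)}4 .
\]
\item On $[\frac12,\frac34]$, the function $\psi$ is linear.
\item On $[\frac34,1]$, we have $\psi(y)\ge y-\frac14$.
\end{itemize}

\emph{The bound $\sigma\ge b(y)$.} If $y=r/4$, then $\sigma\ge r/2-r/4=b(y)$. If $r/4<y\le\frac12$, then $c\le\kappa$ by \eqref{eq:adm}, so $\sigma\ge\psi(y)-\kappa y$. This expression is linear in $y$, so it is enough to compare it with $b$ at $y=\frac r4$, $\frac14$, and $\frac12$. The first comparison holds because $\kappa\le1$, and the second because $\kappa\le r^2$. For the third, $\kappa\le r/5$ gives
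\[
\psi(\tfrac12)-\tfrac\kappa2-\tfrac38\ \ge\ \frac{10r^2-14r+5}{40}\ >\ 0,
\]
since the discriminant is $196-200<0$. If $y>\frac12$, then $c=0$ and $\sigma=\psi(y)$. We have $\psi\ge b$ at $\frac12$ and on $[\frac34,1]$, and both functions are linear in between.

\emph{The bound on $\sigma+c/2$.} The target is $\frac34-f(1-d)=\max\{0,\frac34-\frac1{4r}\}$. We know that $\sigma\ge0$, so we may assume $r>0$ and compare with $T=\frac34-\frac1{4r}<\frac12$. Note that
\[
\sigma+\tfrac c2=\psi(y)+c\,(\tfrac12-y)\qquad\text{and}\qquad\psi(\tfrac12)-T=\tfrac{1-r}4\big(\tfrac1r-r\big)\ge0 .
\]
If $y\ge\frac12$, then $c\,(\frac12-y)=0$ by \eqref{eq:adm}, and $\psi(y)\ge\min\{\psi(\frac12),\frac12\}\ge T$.

If $y<\frac12$, then $c\ge\kappa$ by \eqref{eq:adm}, so $\sigma+\frac c2\ge\psi(y)+\kappa(\frac12-y)$. This expression is linear in $y$ and is at least $T$ at $y=\frac12$. At $y=\frac r4$, its difference from $T$ is
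\[
\frac{\kappa\,r(2-r)-(1-r)(2r-1)}{4r}.
\]
This is nonnegative for $r\le\frac12$. For $\frac12<r<1$ we have $\kappa=r/5$, and five times the numerator equals
\[
-r^3+12r^2-15r+5=(1-r)\big(r-\tfrac23\big)^2+\frac{87r^2-119r+41}9 .
\]
The last quadratic has discriminant $14161-14268<0$, so the whole expression is positive.
\end{proof}

Together, these two claims account for every edge outside $H$.

\begin{claim}\label{cl:unseen}
Let $(y,c,d)$ and $(y',c',d')$ be admissible, with shares $\sigma$ and $\sigma'$. If $d+d'\ge1$, then
\[
\sigma+\sigma'+\tfrac12cc'\ge\tfrac34 .
\]
\end{claim}
\begin{proof}
Assume $d\ge d'$, and let $t=\min\{d',\frac12\}$. Then $d\ge1-t\ge\frac12$. By Claim~\ref{cl:high} and the monotonicity of $f$,
\[
\sigma\ge c\,f(1-t)+(1-c)\big(\tfrac34-f(t)\big).
\]
We also have
\[
\sigma'\ge f(t)\qquad\text{and}\qquad\sigma'+\tfrac{c'}2\ge\tfrac34-f(1-t).
\]
If $d'<\frac12$, this is Claim~\ref{cl:low}. If $d'\ge\frac12$, then $f(t)=f(1-t)=\frac14$, and Claim~\ref{cl:high} gives $\sigma'\ge\frac{c'}4+\frac{1-c'}2$, which implies both inequalities. Therefore
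\[
\sigma'+\tfrac12cc'=c\,\big(\sigma'+\tfrac{c'}2\big)+(1-c)\,\sigma'\ \ge\ c\,\big(\tfrac34-f(1-t)\big)+(1-c)f(t).
\]
Adding the bound on $\sigma$ gives $\frac34$.
\end{proof}

\subsection{Adding Up the Shares}\label{sec:sum}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\sigma_v$ be the share of $(\tilde y_v,\tilde c_v,d_v)$. By $(P4)$ and Claim~\ref{cl:balance},
\begin{equation}\label{eq:total}
|x|\ \ge\ \sum_v\sigma_v+Z-25\epsilon n .
\end{equation}
By Claims~\ref{cl:high} and~\ref{cl:low}, every vertex has $\sigma_v\ge b(\tilde y_v)\ge0$.

Take an edge $uv\in M^\star\cap K$. The properties of $b$ and $(P2)$ give
\[
\sigma_u+\sigma_v\ \ge\ \tfrac34-(1-\tilde y_u-\tilde y_v)_+\ \ge\ \tfrac34-z_{uv}-\xi_u-\xi_v .
\]
Now take an edge $uv\in M^\star\setminus K$. It is not in $H$, so $d_u+d_v\ge1$ by \eqref{eq:levels}. Claim~\ref{cl:unseen} and $(P1)$ give
\[
\sigma_u+\sigma_v\ \ge\ \tfrac34-\tfrac12\tilde c_u\tilde c_v\ \ge\ \tfrac34-\tfrac12c_uc_v-\xi_u-\xi_v .
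\]
Summing over $M^\star$ and using $(P1)$ and $(P3)$,
\[
\sum_v\sigma_v+Z\ \ge\ \frac34|M^\star|-\frac12\sum_{uv\in M^\star\setminus K}c_uc_v-2\epsilon n .
\]
Combining this with \eqref{eq:total} proves the lemma.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:reduction}}\label{app:reduction}

Assume that $1/\epsilon\ge6$ is an integer, and let $\gamma=\epsilon^3$. We obtain ratio $3/4-O(\epsilon)$, and the theorem follows by rescaling $\epsilon$.

\paragraph{Contracting Vertices:} For each $j=0,\dots,\lceil\log_2n\rceil$, let $N_j=2^{j+1}/\epsilon^2$, and draw $O(\epsilon^{-1}\log n)$ independent uniformly random maps $h:V\to[N_j]$. Let $G_h$ be the simple graph on $[N_j]$ obtained by identifying vertices with the same image and discarding loops. Then $\mu(G_h)\le\mu(G)$. With counters for parallel edges, an update to $G$ causes at most one update to $G_h$.

Fix a nonempty set $S$ of $s\le2^{j+1}$ vertices. Say that a vertex of $S$ \emph{collides} if its image equals that of an earlier vertex of $S$. With $t=\lfloor\epsilon s\rfloor+1$, the probability that more than $\epsilon s$ vertices collide is at most
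\[
\binom st\Big(\frac s{N_j}\Big)^t\le(e\epsilon)^t\le2^{-\epsilon s}.
\]
So the probability that this happens for all maps of scale $j$ is at most $n^{-Cs}$, for a constant $C$ of our choice. By a union bound, w.h.p.\ every such set $S$ has a map with at most $\epsilon s$ collisions. This event does not depend on the updates. When it holds and $2^{j-1}<\mu(G)\le2^j$, we take $S$ to be the vertex set of a maximum matching. Then some map $h$ of scale $j$ has $\mu(G_h)\ge(1-4\epsilon)\mu(G)$.

\paragraph{Tracking Each Contracted Graph:} Let $G_h$ have $N$ vertices. If $\gamma N<1$, we recompute $\mu(G_h)$ after each update, in $\poly(1/\epsilon)$ time. Otherwise, we divide time into periods of $p=\lfloor\gamma N\rfloor$ updates. During each period, we feed the updates of the previous period to the data structure of Lemma~\ref{lem:semi}. We then query it $O(\gamma^{-2}\log n)$ times and average the answers. Spread evenly over the period, this work costs $\sqrt N\cdot\poly(\log n,1/\epsilon)$ per update.

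The queried graph is fixed before the queries draw their randomness. So, even against an adaptive adversary, Hoeffding's inequality shows that the average is w.h.p.\ within $\gamma N$ of its expectation. We subtract $3\gamma N$ from the average and use the result throughout the next period. During that period, $G_h$ differs from the queried graph by at most $2p$ updates. Hence the estimate lies w.h.p.\ between $\frac34\mu(G_h)-7\gamma N$ and $\mu(G_h)$. In the first period we use the estimate $0$, which also satisfies these bounds.

\paragraph{The Output:} We report the maximum of $0$ and the estimates of all the graphs $G_h$. W.h.p.\ this is at most $\mu(G)$. For the scale with $2^{j-1}<\mu(G)\le2^j$, we have $\gamma N_j\le4\epsilon\mu(G)$, so the output is at least $(3/4-O(\epsilon))\mu(G)$. There are $O(\epsilon^{-1}\log^2n)$ contracted graphs, each with $O(n/\epsilon^2)$ vertices. The worst-case update time is therefore $\sqrt n\cdot\poly(\log n,1/\epsilon)$. \qed

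\end{document}
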